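\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\del}}
\newcommand{\ddb}{i\del\dbar}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ini}{\operatorname{in}}

\title{K-polystable manifolds with unbounded Mabuchi energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every dimension at least five we construct a smooth polarised variety
which is K-polystable, but whose Mabuchi energy is not bounded below. In
particular K-semistability does not imply a lower bound for the Mabuchi
energy. We also find a K\"ahler class on a toric surface in which the energy
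is unbounded below, although Chen's continuity path can be solved for all
$t<1$.
\end{abstract}

\maketitle

\section{Introduction}
The existence of constant scalar curvature K\"ahler (cscK) metrics is
governed by the Mabuchi energy. By the work of Chen-Cheng~\cite{CC}, such a
metric exists when the energy is proper, and Boucksom-Jonsson~\cite{BJ} and
Darvas-Zhang~\cite{DZ} have expressed properness through strengthened forms
of K-stability. There is a parallel question about the borderline case. A
lower bound for the energy implies K-semistability (see~\cite{PT},
\cite{BHJ}), and for Fano manifolds with the anticanonical polarisation
C.~Li~\cite{Li} proved the converse. It is natural to expect the same for all
polarisations, and this is the semistable form of the Yau-Tian-Donaldson
conjecture. An analytic version of the problem, for which see~\cite{CC}, asks
whether the energy is bounded below whenever the continuity path of
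Chen~\cite{Chen} can be solved for all $t<1$. For other recent work on
K-semistable manifolds see Tian-Zhang~\cite{TZ}.

In this paper we answer both questions in the negative. In fact we show in
Theorem~\ref{thm:main} that even K-polystability, with respect to all normal
test-configurations, does not give a lower bound. The examples exist in every
dimension $n\geqslant5$. Theorem~\ref{thm:surface} shows that the analytic
version fails already on a toric surface, with a K\"ahler class that we do
not require to be rational.

The closest earlier examples go back to
Apostolov-Calderbank-Gauduchon-T\o nnesen-Friedman~\cite{ACGT}. These are
projective bundles on which a polynomial obstructing existence has an
irrational double root. A K-polystable fivefold of this kind with no cscK
metric has been announced by J.~Liu~\cite{Liu}. An isolated root destroys
properness, but it leaves the energy of the metrics in the ansatz bounded
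below (see H.~Li~\cite{HLi}). To lose the lower bound we make the obstruction
vanish on a whole interval. This is modelled on the parallelograms in
Donaldson's conjectural decomposition of a semistable polygon (\cite{Don02},
see also~\cite{Sz08}). To keep K-polystability we arrange that the interval
is measured along an irrational vector field.

A related work is Sz\'ekelyhidi's study~\cite{Sz} of the greatest Ricci
lower bound. There the continuity path is controlled by the Mabuchi energy
plus a multiple of a functional $\J_\alpha$, and this sum is tested on the
metrics swept out by the flow of a holomorphic gradient field. The matching
lower bound comes from solving the equality case of a one-dimensional
inequality, and then repairing the boundary behaviour in a thin region. We use
the same sum in Theorem~\ref{thm:surface}, and two of our steps resemble these
arguments. In Section~\ref{sec:flow} we let the flow time
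depend on the level of the Hamiltonian, which produces a logarithmic term in
the energy. In Section~\ref{sec:polygons} we start with a region in which
Donaldson's inequality is an equality in one direction, and we close it up
with thin stable caps. In Section~\ref{sec:test} we deal with
test-configurations that need not have any symmetry.

\section{The Mabuchi energy along a vector field}\label{sec:flow}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with a K\"ahler class
$\Omega$. For $\omega\in\Omega$ we write
$S(\omega)=\Lambda_\omega\mathrm{Ric}(\omega)$ for the scalar curvature,
$\bar S$ for its average, and $d\mu=\omega^n/((2\pi)^nn!)$. Fix a metric
$\alpha\in\Omega$. Up to additive constants, the Mabuchi energy $\M$ and the
functional $\J_\alpha$ are determined by their derivatives along paths
$\omega_t=\omega+\ddb\phi_t$:
\[ \frac{d}{dt}\M=\int_X\dot\phi_t(\bar S-S(\omega_t))\,d\mu_t,\qquad
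\frac{d}{dt}\J_\alpha=\int_X\dot\phi_t(\Lambda_{\omega_t}\alpha-n)\,d\mu_t.\]
The critical points of $\M+\epsilon\J_\alpha$ are the solutions of
\begin{equation}\label{eq:path}
S(\omega)-\bar S=\epsilon(\Lambda_\omega\alpha-n).
\end{equation}
With $\epsilon=(1-t)/t$ this is Chen's continuity path. The definition of
K-polystability is recalled in Section~\ref{sec:test}.

\begin{thm}\label{thm:main}
For every $n\geqslant5$ there is a smooth projective variety $X$ of dimension
$n$, with an ample line bundle $L$, such that
\begin{itemize}
\item $(X,L)$ is K-polystable,
\item there are metrics $\omega_t\in2\pi c_1(L)$ and a constant $c>0$ with
$\M(\omega_t)\leqslant-c\log t$ for all large $t$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:surface}
There is a K\"ahler class $\Omega$ on a smooth toric surface such that
Equation~\eqref{eq:path} has a solution for every metric $\alpha\in\Omega$ and
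every $\epsilon>0$, while $\M$ is not bounded below. More precisely there are
$c,C>0$ such that for small $\epsilon>0$
\[ C\log\epsilon\leqslant\inf_\Omega\,(\M+\epsilon\J_\alpha)\leqslant
c\log\epsilon.\]
\end{thm}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:flow},
\ref{prop:data} and~\ref{prop:poly}, and Theorem~\ref{thm:surface} is proved
in Section~\ref{sec:surface}.

Suppose that a compact torus $T$ acts on a polarised manifold $(X,L)$, and let
$R_{k,u}$ be the weight spaces of $R_k=H^0(X,kL)$. Fix
$\xi\in\mathrm{Lie}(T)$, viewed as a linear function of the weights. Let
$\omega\in2\pi c_1(L)$ be $T$-invariant, and let $H$ be the corresponding
component of the moment map. We normalise the holomorphic gradient field $V$
of $H$ so that the Lie derivative of $\omega$ along $V$ is $\ddb H$. Then
$VH=|\del H|^2$. For a polynomial $\gamma$ the equivariant Riemann-Roch theorem
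gives (see~\cite{Don05}, \cite{Lah})
\begin{equation}\label{eq:RR}
\sum_u\gamma\big(\xi(u)/k\big)\dim R_{k,u}
=A_0(\gamma)k^n+\tfrac12A_1(\gamma)k^{n-1}+O(k^{n-2}),
\end{equation}
where $A_0(\gamma)=\int\gamma(H)\,d\mu$ and
\[ A_1(\gamma)=\int_X\big(\gamma(H)S-\gamma'(H)\Delta H\big)\,d\mu
=\int_X\big(\gamma(H)S+\gamma''(H)|\del H|^2\big)\,d\mu.\]
These integrals are therefore independent of the invariant metric. By
approximation the same is true for all smooth $\gamma$.

The next formula is familiar for toric manifolds~\cite{Don02}. When $\gamma$
is linear, the metrics in it are the pullbacks of $\omega$ used in~\cite{Sz}.

\begin{prop}\label{prop:flow}
For any smooth convex $\gamma:\R\to\R$ there are metrics
$\omega_t\in2\pi c_1(L)$, for $t\geqslant0$, such that
\[ \M(\omega_t)-\M(\omega)=t\big(A_1(\gamma)-\bar SA_0(\gamma)\big)
-\int_X\log\big(1+t\gamma''(H)|\del H|^2\big)\,d\mu.\]
\end{prop}
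\begin{proof}
Let $\Phi_s$ be the flow of $V$. Put $H_s=H\circ\Phi_s$ and
$\psi_s=\int_0^sH_{s'}\,ds'$, so that $\Phi_s^*\omega=\omega+\ddb\psi_s$ and
$V\psi_s=H_s-H$. For each $y\in X$ the equation $s+t\gamma'(H_s(y))=0$ has a
unique solution $s=s(y)$, smooth in $(t,y)$, because the left side has
$s$-derivative at least 1. Write $\Psi(y)=\Phi_{s(y)}(y)$ and
$\hat H=H\circ\Psi$. The map $\Psi$ is a diffeomorphism, with inverse
$x\mapsto\Phi_{t\gamma'(H(x))}(x)$. Define
\[ \phi_t=\psi_s-s\hat H-t\gamma(\hat H),\qquad\text{where }s=s(y).\]
This is a critical value of $(s,\eta)\mapsto\psi_s(y)-s\eta-t\gamma(\eta)$, so
we may hold $s$ and $\hat H$ fixed when computing its first derivatives. Hence
$\dot\phi_t=-\gamma(\hat H)$ and $H+V\phi_t=\hat H$.

Let $q=|\del H|^2\circ\Psi$ and $b=t\gamma''(\hat H)$. Differentiating the
equation for $s$ gives $ds=-\frac{b}{1+bq}\,dH_s$, where on the right $s$ is
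held fixed. With the same convention
\[ \omega_t:=\omega+\ddb\phi_t
=\Phi_s^*\omega-\frac{b}{1+bq}\,i\del H_s\wedge\dbar H_s.\]
Relative to $\Phi_s^*\omega$ this form has one eigenvalue $(1+bq)^{-1}$, and
the others are 1. So it is K\"ahler, and its Hamiltonian is $\hat H$. Since
$1+Vs=(1+bq)^{-1}$, we also get
\[ \omega_t^n=\Psi^*\omega^n,\qquad
|\del\hat H|_{\omega_t}^2=V\hat H=\frac{q}{1+bq}.\]
Computing $A_0$ and $A_1$ with the metric $\omega_t$, we find
\[ \frac{d}{dt}\M(\omega_t)=\int_X\gamma(\hat H)(S(\omega_t)-\bar S)\,d\mu_t
=A_1-\bar SA_0-\int_X\frac{\gamma''(H)|\del H|^2}
{1+t\gamma''(H)|\del H|^2}\,d\mu.\]
It remains to integrate in $t$.
\end{proof}

\section{Constructing semistable polygons}\label{sec:polygons}
Fix an area form $dA$ on $\R^2$ and a lattice $N$ of linear functions. On an
edge with primitive inward normal $\nu\in N$, define the measure $d\sigma$ by
$|d\sigma\wedge d\nu|=dA$. A convex polygon is \emph{Delzant} if the normals at
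each vertex form a basis of $N$. Its vertices need not be rational. Given
weights $v,w$, we set
\[ \LL_P(f)=\int_{\del P}fv\,d\sigma-\int_Pfw\,dA.\]

Fix a linear function $\xi$, no nonzero multiple of which lies in $N$. By a
\emph{chord} of a convex set we mean its intersection with a level set of
$\xi$. Every point of a chord is a convex combination of the two ends.
Distributing its mass to the ends accordingly, we turn a measure into a
measure on the boundary, which we call its \emph{sweep}. Sweeping a positive
measure does not decrease the integral of a convex function, and it preserves
the integral of an affine one.

Let $W$ be a wedge or a strip, whose sides have primitive normals
$\nu_0,\nu_1$. We assume that for levels of $\xi$ in a neighbourhood of
$[1,2]$ the following hold.
\begin{itemize}
\item The chords of $W$ are segments joining the two sides.
\item The weights are continuous, $v>0$, and $w>0$ in the interior of $W$.
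\item The sweep of $w\,dA$ equals $v\,d\sigma$.
\end{itemize}
We will attach a cap to each end of the band
$W\cap\{1\leqslant\xi\leqslant2\}$. We describe the cap at $\xi=2$. For the
other one, replace $\xi$ by $3-\xi$. If $Q$ is a cap, then the chord along
which it is attached is always left out of the boundary integral in $\LL_Q$.

Choose an affine function $r$ equal to $i$ at the point $q_i$ where the chord
$\xi=2$ meets side $i$. Multiplying $dA$ by a constant, we can assume that
$dA=d\xi\,dr$. Let $\tau=q_1-q_0$. On an edge with normal $\nu$ we then have
$d\sigma=d\xi/|\nu(\tau)|$. Writing $w_*(r)$ for the restriction of $w$ to this
chord, the last assumption says that the numbers $a_i=v(q_i)/|\nu_i(\tau)|$
satisfy
\[ a_0=\int_0^1(1-r)w_*\,dr,\qquad a_1=\int_0^1rw_*\,dr.\]

By the theory of continued fractions there are bases $\nu,\nu'$ of $N$,
arbitrarily close in direction to $-\xi$, with $\nu(\tau)>0>\nu'(\tau)$
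arbitrarily small. The vectors $j\nu+\nu'$ and $\nu+j\nu'$ are primitive. So
every open interval contains the value on $\tau$ of primitive vectors that are
as close in direction to $-\xi$ as we like. For $i=0,1$ we can therefore fix
primitive vectors $\nu_{i1},\nu_{i2},\nu_{i3}$, turning successively from
$\nu_i$ towards $-\xi$, such that the ratios
$m_{ij}=\nu_i(\tau)/\nu_{ij}(\tau)$ satisfy
\begin{equation}\label{eq:heavy}
m_{i1}>1>m_{i2}>0,\qquad m_{i3}>1,\qquad
|\nu_{i3}(\tau)|<\frac{\min_{[q_0,q_1]}v}{2(a_0+a_1)}.
\end{equation}

Given parameters $\theta=(\alpha_0,\beta_0,\alpha_1,\beta_1)$ with
$0<\alpha_i<\beta_i<1$, let $m_i(s)$ be the step function equal to
$m_{i1},m_{i2},m_{i3}$ on $[0,\alpha_i],[\alpha_i,\beta_i],[\beta_i,1]$. There
is a choice $\theta_*$ for which
\begin{equation}\label{eq:moments}
\int_0^1(m_i-1)\,ds=\int_0^1s(m_i-1)\,ds=0.
\end{equation}
Indeed the first equation defines a segment of pairs $(\alpha_i,\beta_i)$. The
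second integral is positive at the end where $\alpha_i=0$, and negative at the
end where $\beta_i=1$. For $\theta=\theta_*$ and any integrable convex $f$ on
$(0,1)$ we then have
\begin{equation}\label{eq:1d}
\int_0^1f\,(m_i-1)\,ds\geqslant0,\quad\text{with equality only for affine }f.
\end{equation}
To see this, subtract from $f$ the affine function agreeing with it at
$\alpha_i$ and $\beta_i$. The integrand becomes non-negative. We fix $\eta>0$
such that $2\eta<\alpha_i<\beta_i<1-2\eta$ at $\theta_*$.

For small $\delta>0$ put $s=(\xi-2)/\delta$. We build a \emph{$\delta$-cap} $Q$
with parameters $\theta$ as follows. On side $i$, follow $\del W$ from $s=0$ to
$s=\delta$. Continue along edges with normals $\nu_{i1},\nu_{i2},\nu_{i3}$,
changing direction at $s=\alpha_i$ and $s=\beta_i$. Close up with an edge
through the point $(s,r)=(1,1/2)$, whose primitive normal $\nu$ is close in
direction to $-\xi$, has length at least $\delta^{-2}$, and satisfies
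$|\nu(\tau)|\leqslant\delta$. Finally make each corner Delzant by inserting the
normals of its minimal resolution. We do this with cuts that are independent
of $\theta$, and so small that the new edges have diameter $O(\delta^3)$ and
total $\sigma$-measure $O(\delta^2)$. We will use the standard fact that the
normals inserted between $\nu'$ and $\nu''$ lie in the triangle with vertices
$0,\nu',\nu''$. We also allow the edges to be translated by amounts small
enough to preserve the normal fan and these estimates.

In the coordinates $(s,r)$ the caps converge to the unit square as
$\delta\to0$. The closing edge and the inserted edges have total
$\sigma$-measure $O(\delta^2)$.

\begin{lem}\label{lem:balance}
Let $e_\delta\to0$ be linear functionals on the space of affine functions of
$(s,r)$. For small $\delta$ there are $\delta$-caps $Q_\delta$, with parameters
$\theta_\delta\to\theta_*$, such that $\delta^{-1}\LL_{Q_\delta}=e_\delta$ on
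affine functions.
\end{lem}
\begin{proof}
Keep $\beta_1$ fixed. The restriction $E_\delta(\theta)$ of $\delta^{-1}\LL_Q$
to affine functions is continuous in $\theta$, and it converges uniformly near
$\theta_*$ to
\[ E_0(\theta)(f)=\sum_{i=0,1}a_i\int_0^1f(s,i)\,(m_i(s)-1)\,ds.\]
By~\eqref{eq:moments} we have $E_0(\theta_*)=0$. The derivatives of $E_0$ in
$\alpha_0,\beta_0,\alpha_1$ are nonzero multiples of evaluation at
$(\alpha_0,0),(\beta_0,0),(\alpha_1,1)$. These points are not collinear, so
$E_0$ is a local diffeomorphism. Now apply Brouwer's theorem to
$x\mapsto x-E_\delta(E_0^{-1}x)+e_\delta$ on a small ball. Its fixed points
tend to zero with $\delta$.
\end{proof}

\begin{prop}\label{prop:cap}
Let $Q_\delta$ be $\delta$-caps with parameters $\theta_\delta\to\theta_*$. Let
$v_\delta$ and $w_\delta\geqslant w$ be continuous weights on $Q_\delta$, equal
to $v$ and $w$ for $s\leqslant\eta$, with
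$\sup(|v_\delta-v|+|w_\delta-w|)\to0$. Suppose that the functional
$\LL_{Q_\delta}$ formed with these weights vanishes on affine functions. Then
for small $\delta$ we have $\LL_{Q_\delta}(f)\geqslant0$ for all continuous
convex $f$, and equality implies that $f$ is affine on every chord.
\end{prop}
\begin{proof}
We use the coordinates $(s,r)$ and divide all measures by $\delta$. Let
$B=Q_\delta\cap\{\eta\leqslant s\leqslant1-\eta\}$. Let $\sigma'$ be
$v_\delta\,d\sigma$ minus the sweep of $w_\delta\,dA|_{Q_\delta\setminus B}$.
We first check that $\sigma'\geqslant0$ for small $\delta$, by comparing
densities with respect to $ds$. There are three cases outside $B$.
\begin{itemize}
\item At a point of $\del W$, the chord of $Q_\delta$ is part of the chord of
$W$. Shortening a chord at one end reduces the mass swept to the other end, so
the swept density is at most that of $v\,d\sigma$.
\item At the other points with $s<\eta$, the swept density on side $i$ is
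$a_i+o(1)$. The normal $\nu$ is $\nu_{i1}$, or one of the finitely many
inserted between $\nu_i$ and $\nu_{i1}$. So $|\nu(\tau)|<|\nu_i(\tau)|$, and
the density of $v\,d\sigma$ exceeds $a_i$ by a definite amount.
\item For $s>1-\eta$ the swept density is at most $a_0+a_1+o(1)$. Every normal
satisfies $|\nu(\tau)|\leqslant\max_i|\nu_{i3}(\tau)|$, so by~\eqref{eq:heavy}
the density of $v_\delta\,d\sigma$ is larger.
\end{itemize}
Only finitely many normals occur over a compact subinterval of $0<s<1$. Over
such an interval the density of $\sigma'$ is therefore bounded below on both
sides, uniformly for small $\delta$. On side $i$ it converges almost everywhere
to $a_i(m_i-\mathbf{1}_{[0,\eta]\cup[1-\eta,1]})$.

Set $\LL'(f)=\int f\,d\sigma'-\int_Bfw_\delta\,ds\,dr$. Then $\LL'$ vanishes on
affine functions, and $\delta^{-1}\LL_{Q_\delta}(f)\geqslant\LL'(f)$ for convex
$f$. Equality holds only if $f$ is affine on the chords outside $B$.
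Subtracting an affine function, we can assume that
$f\geqslant0=f(\frac12,\frac12)$. It is enough to show that for small $\delta$
we have $\LL'(f)>0$ unless $f$ vanishes on $B$.

If this fails, then along a sequence $\delta\to0$ there are such functions
$f_\delta$ with
\[ \int f_\delta\,d\sigma'\leqslant\int_Bf_\delta w_\delta\,ds\,dr=1.\]
Let $b_\delta(s)$ be the sum of the values of $f_\delta$ at the ends of the
chord at level $s$. The $b_\delta$ are bounded in $L^1_{loc}(0,1)$, and
$f_\delta(s,r)\leqslant b_\delta(s)$. So a subsequence converges locally
uniformly on the open square to a convex function $f\geqslant0$. The same bound
shows that the part of $B$ within distance $\rho$ of the sides $r=0,1$
contributes $O(\rho)+o(1)$ to the integral of $f_\delta w_\delta$. Hence
\begin{equation}\label{eq:one}
\int_\eta^{1-\eta}\!\!\int_0^1fw_*\,dr\,ds=1.
\end{equation}
Let $f_i(s)=\lim_{r\to i}f(s,r)$, which is convex in $s$. By convexity along a
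chord, the lower limit of the values of $f_\delta$ at its $i$-th end is at
least $f_i(s)$. Fatou's lemma now shows that the $f_i$ are integrable, and
that
\[ \sum_ia_i\int_0^1f_i\,(m_i-1)\,ds+\int_\eta^{1-\eta}
\Big(a_0f_0+a_1f_1-\int_0^1fw_*\,dr\Big)ds\leqslant0.\]
Both terms are non-negative, by~\eqref{eq:1d} and by sweeping, so both vanish.
Thus the $f_i$ are affine, and $f$ is affine in $r$ for
$\eta<s<1-\eta$. Since $f\geqslant0=f(\frac12,\frac12)$, we get
$f_i(\frac12)=0$. Then $f_i\equiv0$, and so $f\equiv0$. This
contradicts~\eqref{eq:one}.
\end{proof}

Attaching two caps as in the proposition to the band, we get a Delzant polygon
$P$. On the band itself, the contribution to $\LL_P(f)$ is the amount by which
sweeping increases the integral of $f$. So $P$ has the following properties.
\begin{itemize}
\item[(a)] $\LL_P(f)\geqslant0$ for all continuous convex $f$, and equality
implies that $f$ is affine on every chord.
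\item[(b)] $\LL_P(\gamma\circ\xi)=0$ whenever $\gamma$ is smooth and $\gamma''$
is supported in $(1,2)$.
\end{itemize}
From now on we fix such a $\gamma$ which is convex and not affine.

\subsection{A toric surface}\label{sec:surface}
Here we prove Theorem~\ref{thm:surface}. Take $N=\Z x_1+\Z x_2$ and
\[ W=\{0\leqslant x_2\leqslant1\},\quad v=1,\quad w=2,\quad
\xi=x_1+\sqrt2\,x_2.\]
The assumptions on $W$ hold. Lemma~\ref{lem:balance} with $e_\delta=0$,
together with Proposition~\ref{prop:cap}, gives a Delzant polygon $P$
satisfying (a) and (b). This defines a toric surface with a K\"ahler class
$\Omega$, and $\LL_P(1)=0$ means that $\bar S=2$.

Torus invariant metrics in $\Omega$ correspond to symplectic potentials $u$ on
$P$. Fix one of them, $u_0$, with scalar curvature $S_0$. By
Donaldson~\cite{Don02}, up to an additive constant
\[ \M(u)=\LL_P(u)-\int_P\log\det(u_{jk}),\qquad\text{and}\qquad
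\int_Pu_0^{jk}u_{jk}=\LL_P(u)+\int_P(2-S_0)u.\]
Put $\|u\|=\int_P(u-\inf u)$. By the Legendre transform this differs from
Aubin's $J$-functional by a bounded amount. So
$C^{-1}\|u\|-C\leqslant\J_\alpha(u)\leqslant C\|u\|+C$.

Along $u_t=u_0+t\gamma\circ\xi$ property (b) gives
\[ \M(u_t)-\M(u_0)=-\int_P\log\big(1+t\gamma''(\xi)u_0^{jk}\xi_j\xi_k\big)
\leqslant-c\log t\]
for large $t$, while $\J_\alpha(u_t)\leqslant Ct$. Taking $t=1/\epsilon$ gives
the upper bound in the theorem.

For the lower bound, the concavity of $\log\det$ gives
\[ \log\det(u_{jk})\leqslant\log\det(u_{0,jk})-2\log\epsilon
+\epsilon\,u_0^{jk}u_{jk}.\]
Since $\int_P(2-S_0)=0$, we get
$\M(u)\geqslant(1-\epsilon)\LL_P(u)-C\epsilon\|u\|+C\log\epsilon$ for
$\epsilon\leqslant1/2$. By (a), after replacing $\epsilon$ with a fixed
multiple,
\begin{equation}\label{eq:lower}
\M+\epsilon\J_\alpha\geqslant C\log\epsilon
\end{equation}
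on invariant metrics, for small $\epsilon$. In particular
$\M+\epsilon\J_\alpha$ is proper on invariant metrics for every $\epsilon>0$.

Suppose first that $\alpha$ is invariant. The set of $\epsilon>0$ for which
\eqref{eq:path} can be solved is open and contains all large $\epsilon$
(\cite{Chen}, \cite{Has}, \cite{Zeng}). By Berman-Berndtsson~\cite{BB} a
solution is unique, hence invariant, and it minimises $\M+\epsilon\J_\alpha$
among all metrics in $\Omega$. While $\epsilon$ stays in a compact subset of
$(0,\infty)$, properness therefore bounds $\J_\alpha$ and $\M$, and with them
the entropy, of the solutions. Solutions with bounded entropy form a compact
set by Chen-Cheng~\cite{CC}. So \eqref{eq:path} can be solved for all
$\epsilon>0$, and \eqref{eq:lower} holds for all metrics in $\Omega$.

Finally, changing $\alpha$ changes $\J_\alpha$ by a bounded amount
\cite[Lemma 2]{Sz}. So for every $\alpha$ the bound~\eqref{eq:lower} holds, and
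$\M+\epsilon\J_\alpha$ is proper. By~\cite{CC} this gives a solution
of~\eqref{eq:path}, and the proof is complete.

\subsection{A fibration over a curve}
For Theorem~\ref{thm:main} we need a rational polygon, so Brouwer's theorem
alone is not enough. We will use an additional concave function $h$ on $P$, on
which $\LL_P$ depends linearly.

Let $W$ be the positive quadrant, and let
\[ N=\Z x_1+\Z\,\frac{x_1+x_2}{930},\qquad
\ell_1=\frac{19}{30}(31x_1+x_2),\qquad\ell_2=\frac{491}{930}(x_1+x_2).\]
Then $x_1,x_2$ are primitive in $N$, and $\ell_1,\ell_2\in N$. Given a function
$h$ and a number $\kappa$, define
\begin{equation}\label{eq:weights}
v=\ell_1\ell_2h,\qquad w=\kappa\,\ell_1\ell_2-2(\ell_1+\ell_2)h.
\end{equation}

\begin{prop}\label{prop:data}
Let $\xi=\sqrt{186}\,x_1+5x_2$. There are a rational Delzant polygon
$P\subset W\setminus\{0\}$, a rational $\kappa>0$, and a positive function
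\[ h=\ell-\sum_ec_e\max(\rho-l_e,0)\]
on $P$, such that (a) and (b) hold for the weights~\eqref{eq:weights}. Here
$\ell$ is a rational linear function, $e$ runs over six edges of $P$, and $l_e$
is the affine function vanishing on $e$ whose linear part is the primitive
inward normal. The numbers $c_e,\rho$ are positive and rational, and the only
vertices of $P$ with $l_e\leqslant\rho$ are the ends of $e$.
\end{prop}
\begin{proof}
With $c=\frac{19\cdot491}{30\cdot930}$ we have
\[ \ell_1\ell_2=c(31x_1^2+32x_1x_2+x_2^2),\qquad
\ell_1+\ell_2=\frac{625x_1+36x_2}{31}.\]
Take $\kappa=1/c$ and $\ell=\frac{961}{1250}x_1+\frac{31}{72}x_2$. For $h=\ell$
we compute
\[ w=\frac{961c}{25}\,x_1x_2,\qquad v(x_1,0)=\frac{31^3c}{1250}\,x_1^3,\qquad
v(0,x_2)=\frac{31c}{72}\,x_2^3.\]
Use the area form $dx_1dx_2$, and write
$(x_1,x_2)=t\,((1-r)/\sqrt{186},\,r/5)$, so that $\xi=t$. The sweep of $w\,dA$
on either axis is
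\[ \frac{961c}{25}\cdot\frac{t^3\,dt}{12\cdot186\cdot25}
=\frac{31c}{45000}\,t^3\,dt.\]
On the two axes $v\,d\sigma$ equals $\frac{31^3c}{1250\cdot186^2}\,t^3dt$ and
$\frac{31c}{72\cdot5^4}\,t^3dt$, and both coefficients are $\frac{31c}{45000}$.
So the assumptions on $W$ hold at all positive levels.

Consider the cap at $\xi=2$, and its three edges $e$ with normals
$\nu_{02},\nu_{03},\nu_{12}$. On affine functions of $(s,r)$, the functionals
$f\mapsto\delta^{-1}\int_ef\ell_1\ell_2\,d\sigma$ converge as $\delta\to0$ to
functionals $\Lambda_e$. These are positive multiples of evaluation at three
non-collinear points, so they form a basis of the dual space. Apply
Lemma~\ref{lem:balance} with $e_\delta=\delta\sum\Lambda_e$. Then translate the
edges of the cap slightly so that they lie on rational lines. We get caps $Q$
with $\delta^{-1}\LL_Q=\delta\sum\Lambda_e+o(\delta)$ on affine functions.

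Subtracting $(b_e/\rho)\max(\rho-l_e,0)$ from $h$ changes $\LL_Q(f)$ by $b_e$
times a quantity which tends to $-\int_ef\ell_1\ell_2\,d\sigma$ as $\rho\to0$.
So if $\rho$ is a rational number which is small enough depending on $\delta$,
then there are unique $b_e$ making $\LL_Q$ vanish on affine functions, and
$b_e=\delta+o(\delta)$. The new weights satisfy the hypotheses of
Proposition~\ref{prop:cap}, since decreasing $h$ increases $w$. We treat the
cap $Q'$ at $\xi=1$ in the same way, with the same $\rho$. For small $\delta$
we obtain (a) and (b), with $c_e=b_e/\rho>0$ and $h>0$.

It remains to see that the $c_e$ are rational. On affine functions, the
triangle $W\cap\{\xi\leqslant2\}$ with $h=\ell$ contributes zero. So on such
functions $\LL_Q$ agrees with the functional of the union of $Q$ and this
triangle, which is a rational polygon. In the basis $1,x_1,x_2$ the linear
system for the first three $c_e$ thus has rational coefficients. The same is
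then true of the system for the other three, because $\LL_{Q'}=\LL_P-\LL_Q$ on
affine functions.
\end{proof}

Multiplying $h$ and $\kappa$ by a positive integer, we can assume that
$\ell\in N$, $c_e\in\Z$, and $\kappa=2g-2$ for an integer $g\geqslant2$. We can
also dilate $P$ and $\rho$ by a positive integer, replacing $h(x)$ by $kh(x/k)$
and $\xi$ by $\xi/k$. This preserves (a) and (b) by homogeneity.

Given $n\geqslant5$, let $\ell_3,\ldots,\ell_{n-3}$ be positive integer
constants, which are dilated along with $P$. Define
\[\begin{gathered}
\hat P=\{(x,y):x\in P,\ 0\leqslant y_a\leqslant\ell_a(x)
\text{ for }1\leqslant a\leqslant n-3\},\\
\tilde P=\{(x,y,z):(x,y)\in\hat P,\ 0\leqslant z\leqslant h(x)\}.
\end{gathered}\]
In the $x$ variables we use the lattice dual to $N$, and in the others the
standard lattice. After a dilation both are lattice polytopes, $\rho\in\Z$, and
$h\geqslant2g$. The polytope $\hat P$ is Delzant, so it defines a smooth
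polarised toric variety $Y$ of dimension $n-1$, with compact torus $T$.

Let $C$ be a curve of genus $g$ and $o\in C$. The line bundle $\mathcal{O}(o)$
and the one-parameter subgroup $\ell$ give a bundle $X'\to C$ with fibre $Y$.
The polarisation of $Y$ induces a line bundle $L'$, such that the weight $u$
part of $H^0(X',kL')$ is $H^0(C,\ell(u)o)$ for each lattice point
$u\in k\hat P$. Each of our six edges $e$ gives a toric divisor $Y_e\subset Y$.
Choose disjoint sets $Z_e\subset C$ with $c_e$ points each. Let $X$ be the
blowup of $X'$ along the copies of $Y_e$ in the fibres over $Z_e$, for all $e$.
These centres are smooth and disjoint, so $X$ is smooth. Writing $E$ for the
total exceptional divisor, we put $L=L'-\rho E$. Imposing vanishing along the
centres, we find
\begin{equation}\label{eq:sections}
R_{k,u}=H^0(C,D_{k,u}),\qquad
D_{k,u}=\ell(u)o-\sum_ek\max\big(\rho-l_e(u/k),0\big)Z_e,
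\end{equation}
and $\deg D_{k,u}=kh(u/k)$.

The line bundle $L$ is ample. Indeed, every curve in $X$ is numerically
equivalent to an effective sum of $T$-invariant curves, and these lie in
finitely many numerical classes. A fibre of $X\to C$ is either $Y$, or the
union of the two toric varieties obtained by cutting $\hat P$ along $l_e=\rho$.
So $L$ is positive on invariant curves in the fibres. The remaining invariant
curves are the sections given by the vertices of $\hat P$, and the degree of
$L$ on such a section is the value of $h$ at the vertex. Kleiman's criterion
now applies.

For a function $F$ on $\tilde P$, define
\[ \tilde\LL(F)=\int_{\del\tilde P}F\,d\sigma-2g\int_{\hat P}F|_{z=0}
-\bar S\int_{\tilde P}F,\qquad\bar S=\sum_{a\geqslant3}\frac{2}{\ell_a},\]
where all measures are normalised by the lattice. If $F=f(x)$, then integrating
out $y$ and $z$ gives $\tilde\LL(f)=c_0\LL_P(f)$ for a constant $c_0>0$. By
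Riemann-Roch $\dim R_{k,u}=kh(u/k)+1-g$. So the sum in~\eqref{eq:RR} is a sum
over the lattice points of $k\tilde P$, minus $g$ times a sum over those of
$k\hat P$. The Euler-Maclaurin formula shows that
\[ A_1-\bar SA_0=c_0\LL_P(\,\cdot\circ\xi)\]
on polynomials, and hence on all smooth functions. Since $\LL_P(1)=0$, our
$\bar S$ is the average scalar curvature of $(X,L)$. By (b) the linear term in
Proposition~\ref{prop:flow} vanishes for our $\gamma$. The function
$\gamma''(H)|\del H|^2$ is positive on an open set, so we get
$\M(\omega_t)\leqslant-c\log t$ for large $t$. This proves the second assertion
of Theorem~\ref{thm:main}.

\section{Arbitrary test-configurations}\label{sec:test}
A test-configuration for $(X,L)$ is a flat $\mathbf{C}^*$-equivariant polarised
family $\X\to\mathbf{C}$ whose general fibre is $X$, polarised by a multiple of
$L$. As in Li-Xu~\cite{LX} we take $\X$ to be normal. It induces a decreasing
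multiplicative filtration $\F^\lambda R_k$, for $\lambda\in\Z$, whose jumping
numbers are $O(k)$ (see~\cite{WN12}, \cite{BHJ}). After replacing $L$ by a
multiple, $R^0=\mathrm{gr}_\F R$ is the homogeneous coordinate ring of the
central fibre $\X_0$, and both $R=\bigoplus R_k$ and $R^0$ are generated in
degree one. If $w_k$ is the sum of the jumping numbers on $R_k$, the
Donaldson-Futaki invariant is defined by
\[ \frac{w_k}{k\dim R_k}=F_0-\frac{\mathrm{DF}(\X)}{2k}+O(k^{-2}).\]
The pair $(X,L)$ is \emph{K-polystable} if $\mathrm{DF}(\X)\geqslant0$ for all
$\X$, with equality only for product configurations. These are the ones whose
central fibre is isomorphic to the general fibre as a polarised variety.

\begin{prop}\label{prop:poly}
The polarised manifold $(X,L)$ constructed above is K-polystable.
\end{prop}

The proof follows from Lemmas~\ref{lem:DF}, \ref{lem:affine}
and~\ref{lem:product}. Replacing $L$ by a multiple only dilates our polytopes,
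so we may do this freely. We first make the filtration $T$-invariant by passing
to initial terms, as in Codogni-Stoppa~\cite{CS}. The result need not be
finitely generated, and we study it through its concave transform
(\cite{WN12}, \cite{BC}). The use of Clifford's theorem below is borrowed from
Mumford's proof of the stability of curves~\cite{Mum}.

Order the weights $u$ lexicographically, and take the initial term of a section
to be its nonzero component of lowest weight. Let $\G^\lambda R_k$ be spanned
by the initial terms of elements of $\F^\lambda R_k$. This is a $T$-invariant
multiplicative filtration with the same jumping numbers as $\F$. Write
\[ \lambda_k(u,0)\geqslant\lambda_k(u,1)\geqslant\ldots\geqslant
\lambda_k(u,kh(u/k)-g)\]
for its jumping numbers on $R_{k,u}$. For nonzero linear series $U,U'$ on a
curve we have $\dim UU'\geqslant\dim U+\dim U'-1$, as one sees from the orders
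of vanishing at a point. So $\lambda_k(u,j)$ is superadditive in $(k,u,j)$.

Let $G$ be the least upper semicontinuous concave function on $\tilde P$ with
$kG(u/k,j/k)\geqslant\lambda_k(u,j)$ for all $k,u,j$. It is bounded, and so it
is continuous since $\tilde P$ is a polytope \cite[Theorem 10.2]{Roc}. By
superadditivity, $\lambda_k(u,j)/k$ converges to the value of $G$ at an
interior point whenever $(u,j)/k$ converges to that point
(Witt Nystr\"om~\cite{WN14}). Therefore $G$ is non-increasing in $z$, and the
leading term of $w_k$ is $k^{n+1}\int_{\tilde P}G$. To find the next term we
need the following.

\begin{lem}\label{lem:EM}
If $G$ is continuous and concave on a lattice polytope $\Delta\subset\R^n$,
then
\[ \sum_{m\in k\Delta\cap\Z^n}G(m/k)=k^n\int_\Delta G
+\frac{k^{n-1}}{2}\int_{\del\Delta}G\,d\sigma+o(k^{n-1}).\]
\end{lem}
\begin{proof}
Write $G_k(m)=G(m/k)$, and call $m$ inner if $m+[-1,1]^n\subset k\Delta$. For
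inner $m$ the function $y\mapsto2G_k(m)-G_k(m+y)-G_k(m-y)$ is convex and
non-negative on $[-1,1]^n$. So the difference between $G_k(m)$ and the mean of
$G_k$ on the unit cube centred at $m$ is bounded by the sum of these second
differences over $y\in\{\pm1\}^n$. For each $y$ they telescope along
$O(k^{n-1})$ lines, and each line contributes $o(1)$ by uniform continuity. So
the inner points contribute $o(k^{n-1})$ to the difference between the sum and
the integral. The same is clearly true if $G$ is a polynomial.

The rest of this difference is $k^{n-1}\int G\,d\rho_k$, for signed measures
$\rho_k$ of bounded total variation which do not depend on $G$. By the
Euler-Maclaurin formula $\rho_k\to\frac12d\sigma$ on polynomials, and hence on
all continuous functions.
\end{proof}

\begin{lem}\label{lem:DF}
Put $d_j=j+\min(j,g)$. The numbers
$e_k(u,j)=kG(u/k,d_j/k)-\lambda_k(u,j)$ are non-negative, and
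\[ \mathrm{Vol}(\tilde P)\,\mathrm{DF}(\X)
=\tilde\LL(-G)+2\lim_{k\to\infty}k^{-n}\sum_{u,j}e_k(u,j).\]
\end{lem}
\begin{proof}
Let $\lambda=\lambda_k(u,j)$ and $U=\G^\lambda R_{k,u}$, so that
$\dim U\geqslant j+1$. The series $U$ generates a line bundle $M$ on $C$, of
degree $d\geqslant d_j$ by Clifford's theorem and Riemann-Roch. Fix
$(k_0,u_0)$ such that $D=D_{k_0,u_0}$ has degree at least $2g+d$. By the base
point free pencil trick $U^m\cdot H^0(D)=H^0(D+mM)$ for all $m$, and this space
has dimension at least $md_j+1$. Hence
\[ \lambda_{mk+k_0}(mu+u_0,md_j)\geqslant m\lambda-C,\]
with $C$ independent of $m$. Letting $m\to\infty$ and using the continuity of
$G$ gives $e_k(u,j)\geqslant0$.

As $j$ varies, $d_j$ runs through the integers from $0$ to $kh(u/k)$ except for
$1,3,\ldots,2g-1$. So by Lemma~\ref{lem:EM}
\[ w_k+\sum_{u,j}e_k(u,j)=k^{n+1}\int_{\tilde P}G
+\frac{k^n}{2}\Big(\int_{\del\tilde P}G\,d\sigma-2g\int_{\hat P}G|_{z=0}\Big)
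+o(k^n).\]
For large $k$ the total weight $w_k$ is a polynomial with the same leading
term. Also $\dim R_k=\mathrm{Vol}(\tilde P)(k^n+\frac12\bar
Sk^{n-1})+O(k^{n-2})$. The formula follows.
\end{proof}

\begin{lem}\label{lem:affine}
We have $\mathrm{DF}(\X)\geqslant0$. If equality holds, then $G$ is an affine
function of $(x,y)$ with integer coefficients, and $e_k(u,j)=0$ for all but
$o(k^n)$ pairs $(u,j)$.
\end{lem}
\begin{proof}
The function $F=-G$ is convex, and non-decreasing in $z$. Let $\bar F(x,z)$ be
its mean over the $y$ variables. Writing $y_a=t_a\ell_a(x)$ with
$t_a\in[0,1]$, we see that $\bar F$ is convex. Convexity in $y_a$ shows that
the facets $y_a=0$ and $y_a=\ell_a$ together contribute at least
$\int_{\tilde P}2F/\ell_a$ to $\tilde\LL(F)$. For $a\geqslant3$ these terms
cancel the one involving $\bar S$. So
\[\begin{aligned}
c_0^{-1}\tilde\LL(F)\geqslant{}&\int_{\del P}\ell_1\ell_2\int_0^h\bar F\,dz\,
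d\sigma+\int_P2(\ell_1+\ell_2)\int_0^h\bar F\,dz\,dA\\
&+\int_P\ell_1\ell_2\big(\bar F(x,h)+(1-2g)\bar F(x,0)\big)\,dA.
\end{aligned}\]
Put $f=\bar F(\cdot,0)$. Since $\bar F(x,z)\geqslant f(x)$, the right side is
at least $\LL_P(f)$, which is non-negative by (a). Lemma~\ref{lem:DF} gives
$\mathrm{DF}(\X)\geqslant0$.

Suppose that equality holds. Then $\sum e_k=o(k^n)$, the function $F$ is
independent of $z$ and affine in each $y_a$, and $f$ is affine on all chords.
If a convex function is affine along all lines in some direction, then its
derivative in that direction is constant, because its Hessian is a semipositive
matrix of measures. It follows that $F=f(x)+\sum b_a(y_a-\ell_a/2)$ with
constants $b_a$, and that the gradient of $G$ takes values in a line parallel
to $\xi$.

We now use that the $\lambda_k(u,j)$ are integers. The distance from $kG(u/k)$
to $\Z$ is at most $e_k(u,j)$ for every $j$. So its average over the lattice
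points $u\in k\hat P$ tends to zero. The same is then true of
$kG((u+\mathbf{e})/k)-kG(u/k)$, for any lattice vector $\mathbf{e}$. These
difference quotients converge to $\del_{\mathbf{e}}G$ almost everywhere, so the
gradient of $G$ is integral almost everywhere. As $\xi$ is irrational, a line
parallel to it contains at most one lattice point. Therefore
$G=\langle c,\cdot\rangle+b$ with $c$ integral. The distance from $kb$ to $\Z$
tends to zero, so $b\in\Z$. Finally the $e_k(u,j)$ are now non-negative
integers, with sum $o(k^n)$.
\end{proof}

\begin{lem}\label{lem:product}
If $\mathrm{DF}(\X)=0$, then $\X$ is a product configuration.
\end{lem}
\begin{proof}
By the previous lemma $\chi(k,u)=kG(u/k)$ is an integral linear function, and
$\G^\lambda R_{k,u}=0$ for $\lambda>\chi(k,u)$. So
\[ B=\bigoplus_{k,u}\G^{\chi(k,u)}R_{k,u}\]
is a subalgebra of $R$, and $B_k$ has codimension $o(k^n)$ in $R_k$. We can
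also regard $B$ as a subalgebra of $\mathrm{gr}_\G R$.

The lexicographic order induces a filtration on $R^0=\mathrm{gr}_\F R$, whose
associated graded algebra is $\mathrm{gr}_\G R$. Below, elements of $R^0$ are
taken to be homogeneous in $k$ and $\lambda$. A nonzero element $s$ has an
initial form $\ini(s)\in\G^\lambda R_{k,u}/\G^{\lambda+1}R_{k,u}$. Call $s$
\emph{good} if $\lambda=\chi(k,u)$, so that $\ini(s)\in B$. Since $B$ is a
domain, a product of good elements is good, and $\ini$ is multiplicative on
them.

We claim that for any $s\neq0$ there is a good $t$ such that $st$ is good.
Since $\X$ is normal, $\X_0$ has pure dimension $n$ and no embedded components.
So $\dim sR^0_l\geqslant cl^n$ for some $c>0$ and all large $l$. Choose a basis
of each homogeneous piece of $R^0_l$, compatible both with the lexicographic
filtration and with the pullback of that filtration under multiplication by
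$s$. The initial forms of the basis elements $t$ are linearly independent, so
only $o(l^n)$ of these elements are not good. The same holds for the nonzero
products $st$, and there are at least $cl^n$ of those. This proves the claim.

For such a $t$ define $\iota(s)=\ini(st)/\ini(t)$. This is a nonzero rational
section of $kL$, of some weight $u$ with $\chi(k,u)=\lambda$. It does not
depend on $t$, and $\iota(ss')=\iota(s)\iota(s')$. In particular $R^0$ is a
domain. Any finite set of elements can be made good with a common $t$, so
$\iota$ obeys the usual rules for the initial term of a sum. Thus the weight of
$\iota$ defines a valuation on $R^0$, whose associated graded algebra is the
span $R'$ of the sections $\iota(s)$. We have $B\subset R'$ and
$\dim R'_k=\dim R^0_k=\dim R_k$.

Suppose that some $\sigma\in R'_k$ has a nonzero polar divisor $D$. Then
$R'_{2mk}$ contains $B_{2mk}+\sigma^mB_{mk}$. The intersection of $R_{2mk}$ and
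$\sigma^mR_{mk}$ is isomorphic to $H^0(X,m(kL-D))$, so
\[ \dim R'_{2mk}-\dim R_{2mk}\geqslant h^0(mkL)-h^0(m(kL-D))-o(m^n).\]
As $L$ is ample, vanishing to order $m$ at a point of $D$ imposes at least
$c'm^n$ conditions on sections of $mkL$, for some $c'>0$. So the right side is
positive for large $m$, which is a contradiction. Hence $R'\subset R$, and
comparing dimensions gives $R'=R$.

Now lift a basis of weight vectors of $R_1$ to a basis of $R^0_1$. In the
resulting projective embeddings, the ideal of $X$ is the initial ideal of the
ideal of $\X_0$ with respect to the lexicographically ordered weights. So in
the Hilbert scheme $X$ lies in the closure of the orbit of $\X_0$ under the
projective linear group. The test-configuration shows that $\X_0$ lies in the
closure of the orbit of $X$. Orbits are locally closed, so the two orbits
coincide. Thus $\X_0$ is isomorphic to $X$ as a polarised variety.
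\end{proof}

This completes the proof of Proposition~\ref{prop:poly}, and with it that of
Theorem~\ref{thm:main}. Our construction relies on a torus action, and it does
not decide whether the Mabuchi energy of a K-stable manifold can be unbounded
below. It would also be interesting to know whether there are K-polystable
examples in dimension less than five.

\end{document}
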